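\documentclass[letterpaper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb,mathrsfs,titlesec,enumerate}
\usepackage[margin=1in]{geometry}

\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1em}{}

\newcommand{\G}{\mathbb{G}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\QQ}{\mathscr{Q}}
\newcommand{\Sat}{\mathscr{S}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\g}{\mathfrak{g}}

\numberwithin{equation}{subsection}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
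\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rsw}{rsw}

\begin{document}

\title{Nearby cycles of Hecke eigensheaves and preservation of depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a curve with good reduction over a $p$-adic field. By taking nearby cycles on small balls, we attach to an $\ell$-adic sheaf on the generic fiber of $\Bun_G$ a depth and a collection of types, each type being a Higgs field on the special fiber. We prove that the geometric Langlands correspondence preserves depth when $p$ is very good for $G$ or $G = GL_n$. For every $p$, we prove that any type of a Hecke eigensheaf determines the reduction of the eigenvalue on all discs of the same radius. Thus the Hitchin map carries the wild ramification of an automorphic sheaf to the refined Swan conductor of its parameter.
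\end{abstract}

\section{Introduction}

\subsection{} A local system on a curve over a $p$-adic field can be wildly ramified along the special fiber, even when the curve has good reduction. This article determines what that ramification becomes under the geometric Langlands correspondence. The answer has the shape familiar from representations of $p$-adic groups. Each side has a depth, the two depths agree, and the leading term of the ramification is read off from a minimal type. Here a type is a Higgs field on the special fiber, and one reads it by applying the Hitchin map.

Our starting point is the method of \cite{C}, where an exponential sheaf is rescaled and its nearby cycles are computed from equivariance and contraction. We rescale around a point of $\Bun_G$, by an element of the valuation ring. Ordinary nearby cycles kill an automorphic sheaf of positive depth, but the sheaf reappears after the correct rescaling.

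\subsection{} Let $K$ be a complete algebraically closed non-archimedean field of characteristic zero, with valuation ring $\OO$ and residue field $k$ of characteristic $p > 0$. Enlarging $K$, we assume that $|K^{\times}| = \mathbb{R}_{>0}$. Let $X$ be a smooth projective curve over $\OO$ with connected fibers. Let $G \supset B \supset T$ be a split reductive group with a Borel subgroup and a maximal torus. We write $\mathfrak{n}$ for the Lie algebra of the unipotent radical of $B$, $\Lambda$ for the cocharacter lattice, and $W$ for the Weyl group. The stack $\Bun_G$ is smooth over $\OO$.

By a sheaf we mean an ind-constructible complex with coefficients in $\e = \overline{\mathbb{Q}}_{\ell}$, where $\ell \neq p$. Perverse sheaves are locally constructible, and Tate twists are ignored. We denote by $\Psi$ nearby cycles from $K$ to $k$.

Let $U$ be a smooth $\OO$-scheme, $y \in U(\OO)$, and $0 \neq a \in \OO$. The \emph{dilatation} $U_{y,a}$ is obtained by adjoining $f/a$ for all functions $f$ vanishing along $y$. Its generic fiber is $U_K$. If $|a| = 1$ it equals $U$. If $|a| < 1$, its special fiber is the tangent space $T_{y_k}U_k$, and its formal completion is a model of the closed ball of radius $|a|$ around $y$. We write $\Psi_{y,a}$ for nearby cycles on $U_{y,a}$.

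For a sheaf $\F$ on $\Bun_{G,K}$ and a $\check{G}$-local system $\sigma$ on $X_K$, put
\begin{align*}
r(\F) &:= \sup \{ |a| : \Psi_{y,a}\F \neq 0 \text{ for some smooth } U \to \Bun_G \text{ and } y \in U(\OO) \}, \\
r(\sigma) &:= \sup \{ r < 1 : \sigma \text{ is trivial on every closed disc of radius } r \text{ in } X \}.
\end{align*}
The \emph{depths} are $d(\F) := -\log r(\F)$ and $d(\sigma) := -\log r(\sigma)$. We have $d(\sigma) = 0$ exactly when $\sigma$ extends to $X$.

By the spectral decomposition of \cite{AGKRRV}, a simple perverse sheaf on $\Bun_{G,K}$ with nilpotent singular support has a \emph{parameter}, which is a semisimple $\check{G}$-local system on $X_K$. Every semisimple local system occurs, by the geometric Langlands equivalence in characteristic zero (see Theorem 1.3.9 in \cite{GR}).

\begin{theorem}
Let $\F$ be a simple perverse sheaf on $\Bun_{G,K}$ with nilpotent singular support, and let $\sigma$ be its parameter.
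\begin{enumerate}[(i)]
\item If $p$ is very good for $G$, or if $G = GL_n$, then $d(\F) = d(\sigma)$.
\item For arbitrary $G$ and $p$ we have $d(\F) \geq d(\sigma)$, and $d(\sigma) = 0$ implies $d(\F) = 0$.
\end{enumerate}
\label{depth}
\end{theorem}

At the remaining primes we do not claim equality in positive depth.

\subsection{} Fix a nontrivial character of $\mathbb{F}_p$, and write $\LL_{\xi}$ for the Artin-Schreier sheaf attached to a linear form $\xi$ over $k$. A \emph{type} of $\F$ is a triple $(y,a,\xi)$, with $|a| < 1$ and $\xi \in T^*_{y_k}U_k$, such that
\[ \Phi_{\xi}(\F) := R\Gamma_c(T_{y_k}U_k, \Psi_{y,a}\F \otimes \LL_{-\xi}) \neq 0. \]
We call $|a|$ its radius. We will see that $\xi$ comes from the cotangent space of $\Bun_{G,k}$ and that the notion does not depend on the chart. So $\xi$ is a Higgs field, i.e. an element of $H^0(X_k,\g^*_{y_k} \otimes \omega)$.

Let $x \in X(\OO)$. In a suitable trivialization, the value $\xi(x_k)$ vanishes on $\mathfrak{n}$. Its restriction to $\mathfrak{t}$ is then a homomorphism $s : \Lambda \to T^*_{x_k}X_k$, which we call an \emph{eigenvalue} of $\xi$ at $x$. It defines a $\check{T}$-local system $\LL_s$ on the line $T_{x_k}X_k$, by the rule $\mu \mapsto \LL_{s(\mu)}$.

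Say that $\sigma$ has \emph{good reduction} on $X_{x,a}$ if, for each representation $V$ of $\check{G}$, the complex $\Psi_{x,a}(V_{\sigma})$ is a local system of rank $\dim V$. The reduction is then a $\check{G}$-local system on the same line $T_{x_k}X_k$.

\begin{theorem}
Let $G$ and $p$ be arbitrary. Suppose that $\F$ is a Hecke eigensheaf with eigenvalue $\sigma$, or that $\F$ and $\sigma$ are as in Theorem \ref{depth}. Let $(y,a,\xi)$ be any type of $\F$. Then for every $x \in X(\OO)$ the local system $\sigma$ has good reduction on $X_{x,a}$, and its reduction is induced from $\LL_s$, where $s$ is an eigenvalue of $\xi$ at $x$.
\label{types}
\end{theorem}

Two homomorphisms to $\check{T}$ which are conjugate in $\check{G}$ are conjugate under $W$. Therefore all types with a given $a$ have the same image under the Hitchin map, which evaluates the invariant polynomials of $\g^*$ on $\xi$. This image depends only on $\sigma$. It is zero when $|a| < r(\sigma)$. When $|a| = r(\sigma)$ we denote it by $\rsw_a(\sigma)$ and call it the \emph{refined Swan conductor} of $\sigma$.

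\begin{corollary}
In the situation of Theorem \ref{depth}(i), suppose that $|a| = r(\sigma) < 1$. Then $\F$ has types $(y,a,\xi)$, and all of them lie in the Hitchin fiber over a single point $\rsw_a(\sigma) \neq 0$.
\label{hitchin}
\end{corollary}

\subsection{} Recall that a bundle is \emph{very stable} if it has no nonzero nilpotent Higgs field. At such a point we can describe the nearby cycles themselves.

\begin{theorem}
Let $\F$ and $\sigma$ be as in Theorem \ref{depth}, with $p$ arbitrary and $|a| = r(\sigma) < 1$. Suppose that $y_k$ is very stable and that, up to shift, $\F$ is a local system of rank $\rho$ on the open unit ball around $y$. Then it is trivial on the open ball of radius $|a|$, and up to the same shift
\[ \Psi_{y,a}\F \cong \bigoplus_{\xi} \LL_{\xi}^{\oplus m_{\xi}}, \qquad \sum_{\xi} m_{\xi} = \rho. \]
Here $\xi$ runs over the finitely many Higgs fields on $y_k$ lying over $\rsw_a(\sigma)$, and $m_{\xi} \geq 0$.
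\label{stable}
\end{theorem}

\subsection{} The closest earlier work concerns depth zero. Gaitsgory and Raskin \cite{GR} use $\Psi$ to transport the Langlands equivalence to characteristic $p$. The paper \cite{O} completes their result, under hypotheses on $p$, by showing that $\Psi$ does not kill the sheaves whose parameter extends to $X$. Our proofs do not use \cite{O}, and our subject is the parameters which do not extend.

For $G = \G_m$, Theorem \ref{types} is a geometric form of the relation between class field theory and Kato's refined Swan conductor \cite{K}. Depth and minimal types are modeled on Moy and Prasad \cite{MP}. Their de Rham analogues for loop groups are studied in \cite{CK} and \cite{Y}. Measuring ramification by a dilatation followed by a Fourier transform is an idea of Abbes and Saito \cite{AS}. For functions on bundles over a square-zero thickening of a curve, a decomposition indexed by Higgs fields appears in \cite{BKP}.

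The covector attached to a moving Hecke modification was computed in \cite{NY} and \cite{AGKRRV}. That computation gives an upper bound on the exponentials which can occur in $\sigma$. The main point in Theorem \ref{types} is to find their exact multiplicities, although nearby cycles on a ball do not commute with Hecke functors. We use the creation and annihilation maps behind V. Lafforgue's excursion operators \cite{L}. These only involve modifications close to the trivial one, so they can be computed after linearizing, and the computation reduces to the torus.

Theorem \ref{depth} then requires a type which is not nilpotent. We find one in Section \ref{minsec}, by combining the descent argument of \cite{MP} with the contractive charts of \cite{DG}.

\section{Nearby cycles on balls}

\subsection{} Over any valuation ring with algebraically closed fraction field, let $j$ and $i$ denote the inclusions of the generic and special fibers of a separated scheme of finite presentation. By Theorem 1.7 in \cite{HS}, the functor $j_*$ is an equivalence from constructible complexes on the generic fiber to universally locally acyclic (ULA) complexes.

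The functor $\Psi = i^*j_*$ preserves constructibility and is perverse t-exact. It commutes with Verdier duality, external products, extension of the valued field, smooth pullback, and proper pushforward. For any $f$ there are natural maps $f^*\Psi \to \Psi f^*$ and $f_!\Psi \to \Psi f_!$. We extend $\Psi$ to all sheaves by continuity.

Dilatations make sense for flat $\OO$-schemes, and they commute with products. A pointed map of smooth schemes induces its derivative on the special fibers of the dilatations. If $(U',y') \to (U,y)$ is smooth, then $\Psi_{y',a}\F$ is the pullback of $\Psi_{y,a}\F$ along a linear surjection. So the types on $U'$ are the pullbacks of the types on $U$. Applying this to the fiber product of two charts shows that types are independent of the chart and are cotangent to $\Bun_{G,k}$.

\subsection{} We use the following facts about \'{e}tale cohomology of Berkovich spaces. The coefficients are constructible complexes $\mathscr{A}$ over a finite field of characteristic $\ell$.
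\begin{enumerate}[(a)]
\item If $Z$ is a subscheme of the special fiber, then $R\Gamma(Z,\Psi\mathscr{A})$ is the cohomology of $\mathscr{A}$ on the tube of $Z$ (Corollary 3.5 in \cite{B2}).
\item The cohomology of a decreasing intersection of compact analytic domains is the colimit of their cohomologies (Section 4.3 in \cite{B1}).
\item For a morphism of compact spaces, the stalks of the direct image are the cohomologies of the geometric fibers (Theorem 5.3.1 in \cite{B1}).
\item A closed polydisc has the cohomology of a point, with constant coefficients.
\end{enumerate}
When we speak of all balls or all orbits, we allow centers defined over complete algebraically closed extensions of $K$.

\begin{lemma}
Let a closed polydisc $\mathbb{D}$, regarded as an additive group, act on a compact analytic space $\Omega$. If the pullback of $\mathscr{A}$ along every orbit map has zero cohomology, then $R\Gamma(\Omega,\mathscr{A}) = 0$.

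In particular, if $r < |a|$ and $\mathscr{A}$ has zero cohomology on all closed balls of radius $r$ in $U$ whose centers are integral points of $U_{y,a}$, then $\Psi_{y,a}\mathscr{A} = 0$.
\label{average}
\end{lemma}

\begin{proof}
By (c) and (d), pullback along the action map $\mathbb{D} \times \Omega \to \Omega$ does not change cohomology. By (c), the direct image of this pullback along the projection is zero.

For the second assertion, work locally and choose \'{e}tale coordinates on $U$. Translations of size at most $r$ are trivial on the special fiber of $U_{y,a}$. They therefore act on the formal completion of any affine scheme \'{e}tale over $U_{y,a}$. Now apply the first assertion and (a).
\end{proof}

A perverse sheaf $\F$ on $U_K$ has a torsion-free perverse lattice over the integers of a finite extension of $\mathbb{Q}_{\ell}$. Denote its reduction by $\overline{\F}$. By t-exactness, nearby cycles of the lattice are again torsion-free and perverse. Hence $\Psi_{y,a}\F = 0$ if and only if $\Psi_{y,a}\overline{\F} = 0$, for any choice of lattice.

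By (d), a disc has no connected Galois covers of degree a positive power of $\ell$. So an $\ell$-adic local system on a disc or polydisc is trivial as soon as its reduction is unipotent. In particular $r(\sigma)$ depends only on the semisimplification of $\sigma$. By (a), the stalks of $\Psi_{x,a}V_{\sigma}$ are the cohomologies of the open discs of radius $|a|$ in $X_{x,a}$. Thus good reduction on $X_{x,a}$ is equivalent to triviality on these open discs. For $a = 1$, this shows that $r(\sigma) = 1$ if and only if $\sigma$ extends to $X$.

\label{analytic}

\subsection{} The next statement provides the compactness that we will need.

\begin{proposition}
Let $U$ be smooth and affine over $\OO$, and let $\F$ be perverse on $U_K$.
\begin{enumerate}[(i)]
\item If $\Psi_{y,a}\F = 0$ for all $y \in U(\OO)$, then the same holds over every algebraically closed valued extension of $K$.
\item The set of $|a|$ such that $\Psi_{y,a}\F \neq 0$ for some $y$ is either empty or of the form $(0,r]$.
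\end{enumerate}
\label{max}
\end{proposition}

\begin{proof}
We may replace $\F$ by $\overline{\F}$. The schemes $U_{y,a}$ are the fibers of a single family $\mathscr{E} \to U \times \A^1$, the deformation to the normal cone of the diagonal.

Let $K'$ be an algebraically closed valued extension of $K$, of any rank, with valuation ring $\OO'$. Let $z = (y,a)$ be an $\OO'$-point with $a \neq 0$. ULA complexes with finite coefficients descend along filtered colimits of base rings (Proposition 1.8 in \cite{HS}). So $z$ factors through a finitely presented scheme $S_1$ over $U \times \A^1$, such that $j_*\overline{\F}$ is pulled back from a ULA complex $\mathscr{A}_1$ on $\mathscr{E}_{S_1}$. Likewise, the generic point of $z$ factors through a finite type scheme $S_2$ over $S_{1,K}$, over which $\mathscr{A}_1$ is isomorphic to the pullback of $\overline{\F}$.

Suppose that another point $z'$ has compatible lifts to $S_1$ and $S_2$. Then $\Psi_{z'}\overline{\F}$ is a fiber of $\mathscr{A}_1$. It vanishes exactly when the closed point lands in a certain constructible subset of $S_1$. Thus $z$ satisfies a formula in the first-order language of valued fields, with parameters in $K$, on whose solutions the vanishing of nearby cycles has a constant truth value. By the compactness theorem, the condition $\Psi_{y,a}\overline{\F} = 0$ is given by one formula, valid for all $K'$. Now (i) follows from the model completeness of algebraically closed valued fields.

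By (i) and Lemma \ref{average}, the set in (ii) is empty or an interval starting at $0$. Let $|a|$ be its supremum, and suppose that it is not attained. Over an ultrapower $K'$ we find $y$ and $\varepsilon \in \OO'$ with $\Psi_{y,a\varepsilon}\overline{\F} \neq 0$, and with $|\varepsilon| > |b|$ for all $b$ in the maximal ideal of $\OO$.

The valuation ring $\OO'' := \OO'[1/\varepsilon]$ still dominates $\OO$, and over it $U_{y,a\varepsilon} = U_{y,a}$. By (i), the complex $j_*\overline{\F}$ on $U_{y,a\varepsilon}$ vanishes over the closed point $\mathfrak{p}$ of $\Spec \OO''$. Its restriction over $\OO'/\mathfrak{p}$ is then ULA with zero generic fiber, hence zero. This contradicts $\Psi_{y,a\varepsilon}\overline{\F} \neq 0$.
\end{proof}

Every $K$-point of $\Bun_G$ extends to an $\OO$-point, since it is a modification of the trivial bundle and the Beilinson-Drinfeld Grassmannian is ind-proper. By (b), the stalk at such a point is the colimit of the cohomologies of small balls. So $r(\F) > 0$ for every nonzero perverse $\F$.

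\section{Higgs fields and Hecke modifications}

\subsection{} An element of $\g^*$ defines a section of the bundle on $G/B$ with fiber $\mathfrak{n}^*$, whose Euler number is $\pm|W|$. So some conjugate of it vanishes on $\mathfrak{n}$. The restriction $s \in \mathfrak{t}^*$ of this conjugate lies in the orbit closure, and the orbit of $s$ is closed because $s$ is fixed by $T$. Hence $s = 0$ if and only if all invariant polynomials of positive degree vanish. In this case we call the element \emph{nilpotent}.

A Higgs field is nilpotent if all of its values are. We call it \emph{rationally nilpotent} if it vanishes on the subbundle $\mathfrak{b}$ for some $B$-reduction on $X_k$, or equivalently over $k(X_k)$.

\begin{lemma}
If $p$ is very good for $G$ or $G = GL_n$, then nilpotent Higgs fields are rationally nilpotent, for $G$ and for all of its Levi subgroups.
\label{rational}
\end{lemma}

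\begin{proof}
For $GL_n$, use the flag of kernels. In very good characteristic, an invariant form identifies $\g^*$ with $\g$ and centralizers are smooth. Both properties pass to Levi subgroups by taking fixed points of a torus. By Theorem 26 in \cite{M}, a nilpotent element with separable orbit has an associated cocharacter defined over the ground field. So over $k(X_k)$ it lies in the nilradical of a rational parabolic, and this parabolic contains a rational Borel subgroup.
\end{proof}

We will also use reduction theory in the following form \cite{H}. There is a constant $C_0$ such that every $G$-bundle on $X_k$ has a $B$-reduction for which the line bundles attached to the simple roots have degree at least $-C_0$.

As charts we will often take open subschemes of the stack $\Bun_G^D$ of bundles trivialized along a multiple $D$ of a section of $X$. Over a given quasi-compact open of $\Bun_G$, this is a smooth quasi-projective scheme for $D$ large. Hecke modifications away from $D$ act on it, and its cotangent vectors are Higgs fields with poles along $D$.

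\label{higgs}

\subsection{} A symmetry of a sheaf becomes a translation after dilatation. This is the analogue here of the adelic invariance used in \cite{C}.

Let $f : Z \to U$ be a finitely presented morphism, $\mathscr{B}$ a sheaf on $Z_K$, and $z$ a geometric point of $Z$ over $y_k$. By a \emph{flow} at $z$ we mean a family of \'{e}tale maps $\phi_u : Z \to Z$, defined on an \'{e}tale neighborhood of $(z,0)$ in $Z \times \A^1$, such that $\phi_0$ is the identity and $\phi^*\mathscr{B} \cong \pr^*\mathscr{B}$. Its \emph{velocity} is the derivative at $0$ of $u \mapsto f(\phi_u(z))$.

Put $E = U_{y,a}$, with $|a| < 1$. The special fiber of $Z \times_U E$ is $f^{-1}(y_k) \times E_k$. Let $\nu_z$ be the restriction to $z \times E_k$ of the nearby cycles of $\mathscr{B}$ on $Z \times_U E$.

\begin{lemma}
If there is a flow at $z$ whose velocity $v$ satisfies $\xi(v) \neq 0$, then $R\Gamma_c(E_k,\nu_z \otimes \LL_{-\xi}) = 0$.
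\label{flow}
\end{lemma}

\begin{proof}
In \'{e}tale coordinates on $U$, the scheme $Z \times_U E$ is given by $f = y + aw$. We can write $f \circ \phi_{au} = f + auh$, where $h$ restricts to the constant $v$ on $z \times \A^1_k$. So $\phi_{au}$ lifts to the family of \'{e}tale maps $(z',w) \mapsto (\phi_{au}(z'),w + uh)$. The lift is defined on an \'{e}tale neighborhood of all of $z \times E_k \times \A^1_k$.

By smooth base change, the pullbacks of $\nu_z$ along $(w,u) \mapsto w + uv$ and $(w,u) \mapsto w$ are isomorphic. If $M$ denotes the complex in the statement, it follows that $M \otimes \LL_{\xi(v)}$ is constant on $\A^1_k$. Hence $M = 0$.
\end{proof}

\subsection{} Let $\xi = \xi(t)\,dt$, with $\xi(t) \in \g^*[[t]]$. Denote by $\Gr_{\xi}$ the locus of $g$ in the affine Grassmannian such that $\Ad_g^{-1}\xi$ has no pole. On it we have the function
\[ c_{\xi}(g) := \Res \langle \xi, g'g^{-1} \rangle, \]
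which is independent of the representative $g$ and is regular in the pair $(\xi,g)$.

\begin{lemma}
If $\xi(0)$ vanishes on $\mathfrak{n}$ and restricts to $s$ on $\mathfrak{t}$, then $c_{\xi}$ takes values in the finite group $s(\Lambda) \subset k$.
\label{values}
\end{lemma}

\begin{proof}
Let $\gamma$ be a dominant regular cocharacter and $m \gg 0$. The function is invariant under
\[ (\xi(t),g(t)) \longmapsto (\Ad_{\gamma(\tau)}\xi(\tau^m t),\ \gamma(\tau)g(\tau^m t)). \]
As $\tau \to 0$ the first entry tends to the constant $s$, and the second has a limit by ind-properness. So we may assume that $\xi(t) = s$. Now $c_{\xi}$ is $T$-invariant, so we may also assume that $g = t^{\mu}$. Then $c_{\xi}(g) = s(\mu)$.
\end{proof}

Fix $x \in X(\OO)$ disjoint from $D$, and an \'{e}tale coordinate $t$ vanishing along $x$. The special fiber of $A := X_{x,a}$ is the line with coordinate $u = t/a$. Let $V = V_0 \boxtimes \cdots \boxtimes V_n$ be a finite-dimensional representation of $\check{G}^{n+1}$. We write $H_V$ for the Hecke functor in which the zeroth point is fixed at $x$ and the other $n$ points move.

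Signs are normalized as follows. For the torus, $H_{\mu}\F$ has stalk $\F_{\PP(\mu x')}$ at $(\PP,x')$, and the derivative of $x' \mapsto \PP(\mu x')$ pairs with $\xi$ to give $\langle \xi(x'),\mu \rangle$.

Let $U \subset \Bun_G^D$ be an open subscheme and $E = U_{y,a}$. For a sheaf $\mathscr{G}$ on $(U \times X^n)_K$, put
\[ \Phi_{\xi}(\mathscr{G}) := \pr_!(\Psi_{E \times A^n}\mathscr{G} \otimes \LL_{-\xi}), \]
which is a sheaf on $\A^n_k$.

\begin{proposition}
Let $\F$ be any sheaf on $\Bun^D_{G,K}$, and let $s$ be an eigenvalue of $\xi$ at $x$. Then there are complexes of vector spaces $M_c$ such that
\[ \Phi_{\xi}(H_V\F) \cong \bigoplus_{c \in s(\Lambda)^n} M_c \otimes \LL_c. \]
\label{support}
\end{proposition}

\begin{proof}
We may assume that $\F$ is constructible. We must show that the Fourier transform of $\Psi_{E \times A^n}H_V\F$ vanishes at $(\xi,c)$ whenever some $c_j$ is not in $s(\Lambda)$.

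Compute $H_V\F$ as a proper pushforward from the convolution space $Z \to U \times X^n$ in which the $j^{\text{th}}$ modification comes last. Thus the output bundle $\PP$ is a modification at $x_j$ of an intermediate bundle $\QQ$. Trivialize $\QQ$ near $x$, \'{e}tale locally on $Z$. Then the last modification contributes a factor $X \times \Gr$ to $Z$. The sheaf is an external product, constant along $X$ and equivariant for the arc group along $\Gr$.

This gives two kinds of flows at any point $z$ over $(y_k,x_k,\dots,x_k)$. Let $g$ be the position of $\QQ$ relative to $\PP$ at $z$. The arc group gives, as velocities, the classes in $T_{y_k}U_k$ of all elements of $\Ad_g\g[[t]]$. These are killed by $\xi$ only if $g \in \Gr_{\xi}$. Translation of $x_j$ gives a velocity on which $(\xi,c)$ takes the value $c_j \pm \Res\langle \xi,g'g^{-1} \rangle$. If $g \in \Gr_{\xi}$, this is nonzero by Lemma \ref{values}.

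So Lemma \ref{flow}, applied to $U \times X^n$, gives vanishing at every $z$. We conclude by proper base change.
\end{proof}

\section{Proof of Theorem \ref{types}}

\subsection{} Let $\delta$ be the skyscraper sheaf at the origin of $\A^n_k$. By a \emph{diagram} we mean a pair of morphisms
\[ \delta[-2n] \longrightarrow \bigoplus_c M_c \otimes \LL_c \longrightarrow \delta, \]
where the sum is finite. The first morphism amounts to a vector in each $H^0(M_c)$, and the second to a covector on each. Let $d_c \in \e$ be their pairing.

There are no morphisms of any degree between distinct $\LL_c$, and the derived endomorphisms of $\LL_c$ are the scalars. So a morphism of diagrams which is the identity on the outer terms preserves the numbers $d_c$. This remains true if the morphism is only given after tensoring both diagrams with a nonzero complex of vector spaces.

Fix diagonally invariant maps $\eta : \e \to V$ and $\epsilon : V \to \e$. Let $\Sat$ be the Satake sheaf of $V$ on the Beilinson-Drinfeld Grassmannian, normalized to be perverse on the fibers over $X^n$. Let $\mathbf{1}$ be the skyscraper at the trivial modification over $(x,\dots,x)$. By fusion, $\eta$ followed by the Gysin map and restriction followed by $\epsilon$ give morphisms
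\begin{equation}
\mathbf{1}[-2n] \longrightarrow \Sat \longrightarrow \mathbf{1}.
\label{create}
\end{equation}
We will produce three diagrams from (\ref{create}) and show that they have the same numbers.

\subsection{} Suppose first that $\F$ is a Hecke eigensheaf with eigenvalue $\sigma$. We work on a chart in $\Bun_G^D$, with $D$ large and disjoint from $x$, and put $M := \Phi_{\xi}(\F) \neq 0$.

\begin{proof}[Proof of Theorem \ref{types} for eigensheaves]
\emph{The diagram of $\sigma$.} For a representation $V'$ of $\check{G}$, the eigenproperty and the K\"{u}nneth formula give $\Phi_{\xi}(H_{V'}\F) = M \otimes \Psi_{x,a}V'_{\sigma}$. By Proposition \ref{support} and t-exactness,
\[ \Psi_{x,a}V'_{\sigma} = \bigoplus_{c \in s(\Lambda)} V'_c \otimes \LL_c \]
for some vector spaces $V'_c$. We do not yet know their dimensions.

Base change for the $*$- and $!$-restrictions to the section $x$ gives maps
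\[ \bigoplus_c V'_c \stackrel{\alpha}{\longrightarrow} V'_{\sigma,x} \stackrel{\beta}{\longrightarrow} \bigoplus_c V'_c. \]
The composition $\beta\alpha$ is the identity, because the Gysin map of this section is defined over $\OO$. The projections onto the summands therefore give orthogonal idempotents $e_c := \alpha\pr_c\beta$ of $V'_{\sigma,x}$.

Let (\ref{create}) act on $\F$, and apply $\Phi_{\xi}$. Since the eigenproperty is compatible with fusion, the result is $M$ tensored with a diagram $\mathsf{D}_{\sigma}$, whose numbers are
\begin{equation}
d_c(\mathsf{D}_{\sigma}) = \epsilon \circ (1 \otimes e_{c_1} \otimes \cdots \otimes e_{c_n}) \circ \eta.
\label{dsigma}
\end{equation}

\emph{The linearized diagram.} Using $t$, regard $\Sat$ as a sheaf on the space of modifications of the trivial bundle on $\mathbb{P}^1$ at $0,t_1,\dots,t_n$. Let $\Gamma$ be the open part of the corresponding Schubert variety over $\OO$ where the modified bundle is trivial. Its points are maps
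\[ g : \mathbb{P}^1 \setminus \{ 0,t_1,\dots,t_n \} \longrightarrow G \]
with bounded poles and $g(\infty) = 1$. Let $J$ be the kernel of $G(\OO[t^{-1}]/t^{-N}) \to G(\OO)$, regarded as a group scheme. For $N \gg 0$, taking the jet at infinity embeds $\Gamma$ as a closed subscheme of $J \times \A^n$.

Let $\mathscr{K}$ be the nearby cycles of $\Sat$ on the dilatation of $\Gamma$ at $(1,0)$ with parameter $a$. It is a sheaf on $L \times \A^n_k$, where $L = \Lie J_k$. For $\zeta \in L^*$, put $\mathscr{K}_{\zeta} := \pr_!(\mathscr{K} \otimes \LL_{-\zeta})$.

Now $J$ is the locus of trivial bundles in $\Bun_G^{N\infty}(\mathbb{P}^1)$, and over it $\Sat$ is the Hecke transform of a skyscraper sheaf. So Proposition \ref{support} applies to $\mathscr{K}_{\zeta}$. Thus (\ref{create}) gives a diagram $\mathsf{D}_{\zeta}$ with middle term $\mathscr{K}_{\zeta}$.

The elements of $L^*$ are polynomial $\g^*$-valued forms. Let $L^*_s$ be the affine subspace of those whose value at $0$ vanishes on $\mathfrak{n}$ and restricts to $s$ on $\mathfrak{t}$. Over $L^*_s$, the Fourier transform of $\mathscr{K}$ is supported on $L^*_s \times s(\Lambda)^n$. The construction of $d_c$ can therefore be performed in this family, where it yields an endomorphism of the constant sheaf on $L^*_s$. Hence $d_c(\mathsf{D}_{\zeta})$ is independent of $\zeta \in L^*_s$.

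\emph{Comparison of the two.} Trivialize the input bundle near $(y_k,x_k)$, in such a way that $\xi(x_k)$ vanishes on $\mathfrak{n}$ and restricts to $s$. Near the trivial modification of $y$, this identifies the Hecke correspondence \'{e}tale locally with $U \times \Gamma$. The sheaf to be pushed forward becomes $\F \boxtimes \Sat$. On the dilatation of the correspondence at this point, its nearby cycles are $\Psi_{y,a}\F \boxtimes \mathscr{K}$.

The output map sends this dilatation to $E \times A^n$. On special fibers it is given by its derivative
\[ (v,w,u) \longmapsto (v + [w],u), \]
where $[w] \in T_{y_k}U_k$ is the class of the polar part $w \in L$. We have $\xi([w]) = \zeta(w)$, where $\zeta \in L^*_s$ is the Taylor polynomial of $\xi$ at $x_k$. The map $f_!\Psi \to \Psi f_!$ therefore gives a morphism
\[ M \otimes \mathscr{K}_{\zeta} \longrightarrow \Phi_{\xi}(H_V\F). \]
It need not be an isomorphism. However, it is functorial in the kernel $\Sat$, and it is the identity for the kernel $\mathbf{1}$. So it is a morphism $M \otimes \mathsf{D}_{\zeta} \to M \otimes \mathsf{D}_{\sigma}$, and $d_c(\mathsf{D}_{\sigma}) = d_c(\mathsf{D}_{\zeta})$.

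\emph{The diagram of the torus.} We may now take $\zeta = s\,dt$. Consider the maps $J \stackrel{\iota}{\leftarrow} J_B \stackrel{\pi}{\to} J_T$, where $J_B$ and $J_T$ are the analogues of $J$. The sheaf $\pi_!\iota^*\Sat$ is the degree zero part of the constant term of $\Sat$. By \cite{MV}, the constant term is the Satake sheaf of the restriction of $V$ to $\check{T}^{n+1}$, compatibly with fusion.

The form $\zeta$ on $\Lie J_B$ is pulled back from $\Lie J_T$. So restriction to $\Lie J_B$, followed by $\pi_!\iota^*\Psi \to \Psi\pi_!\iota^*$, is a morphism from $\mathsf{D}_{\zeta}$ to the corresponding diagram for $T$.

For $T$ the Satake sheaf is a sum of constant sheaves on sections over $\A^n$, and the middle term of the diagram is
\[ \bigoplus_{\mu_0 + \cdots + \mu_n = 0} V_0(\mu_0) \otimes \cdots \otimes V_n(\mu_n) \otimes \LL_{(s(\mu_1),\dots,s(\mu_n))}. \]
Let $e^s_c$ be the projection onto the sum of the weight spaces with $s(\mu) = c$. Together with (\ref{dsigma}), we obtain
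\begin{equation}
\epsilon \circ (1 \otimes e_{c_1} \otimes \cdots \otimes e_{c_n}) \circ \eta = \epsilon \circ (1 \otimes e^s_{c_1} \otimes \cdots \otimes e^s_{c_n}) \circ \eta.
\label{identity}
\end{equation}

\emph{Conclusion.} Take $n = 1$ and $V_0 = V_1^*$, with the usual $\eta$ and $\epsilon$. Summing (\ref{identity}) over $c$ gives $\tr(\alpha\beta) = \dim V_1$. So $\alpha$ is an isomorphism, which proves that $\sigma$ has good reduction.

Let $\overline{\sigma}$ be the reduction. An element $\gamma \in \pi_1(\A^1_k)$ acts on $V'_{\sigma,x}$ by $\sum_c \chi_c(\gamma)e_c$, where $\chi_c$ is the character of $\LL_c$. The same formula with $e^s_c$ describes $\LL_s$. Every conjugation invariant function on $\check{G}^n$ has the form $\epsilon \circ (1,g_1,\dots,g_n) \circ \eta$. By (\ref{identity}), all such functions take the same values on $\overline{\sigma}$ and on $\LL_s$.

Both homomorphisms have finite image, so the corresponding tuples in $\check{G}^n$ have closed conjugacy classes \cite{R1}. They are therefore conjugate.
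\end{proof}

\subsection{} Simple sheaves are reduced to eigensheaves by the following lemma.

\begin{lemma}
Let $\F$ and $\sigma$ be as in Theorem \ref{depth}. Every type of $\F$ is a type of a Hecke eigensheaf whose eigenvalue $\sigma'$ has semisimplification $\sigma$.
\label{eigen}
\end{lemma}

\begin{proof}
Let $Z$ be the moduli space of local systems with restricted variation and semisimplification $\sigma$, rigidified at a point $x$. By \cite{AGKRRV} (see Theorem 1.4.5, Proposition 3.7.2, and Theorem 14.3.2), it is a quasi-smooth formal affine scheme, and the spectral action gives a continuous functor
\[ \Theta : \QCoh(Z) \longrightarrow \mathrm{Vect}, \qquad \mathscr{M} \longmapsto \Phi_{\xi}(\mathscr{M} \star \F). \]
The structure sheaf acts by the Hecke functor at $x$ of the regular representation. So $\Theta(\mathcal{O}_Z)$ contains $\Phi_{\xi}(\F)$ as a summand, and its cohomology has at most countable dimension.

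The formal scheme $Z$ is a union of derived subschemes $Z_m$, almost of finite type, whose structure sheaves are bounded Koszul complexes on $\mathcal{O}_Z$. These generate $\QCoh(Z)$. So $\Theta(\mathcal{O}_{Z_m}) \neq 0$ for some $m$. By d\'{e}vissage, $\Theta(\mathcal{O}_S) \neq 0$ for some integral closed subscheme $S \subset Z_m$. Choose $S$ minimal.

Every nonzero function on $S$ then acts invertibly on $\Theta(\mathcal{O}_S)$, whose cohomology is thus a vector space over $\e(S)$. It has at most countable dimension over $\e$, since $\mathcal{O}_S$ has a countable free resolution on $Z_m$. As $\e$ is uncountable, $S$ must be a point $\sigma'$. The object $\mathcal{O}_S \star \F$ is the required eigensheaf.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{types}]
The conclusion holds for $\sigma'$. In particular the restriction of $\sigma'$ to the closed disc has finite monodromy, so its conjugacy class is closed. The restriction of $\sigma$ lies in the closure of this class, and is therefore isomorphic to that of $\sigma'$.
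\end{proof}

\section{Minimal types}

\label{minsec}

\subsection{} The first two results of this section do not involve Hecke functors. Recall that $\F$ is \emph{cuspidal} if its constant terms $\CT_*\F$ vanish for all proper parabolic subgroups.

\begin{proposition}
Let $\F \neq 0$ be a cuspidal perverse sheaf supported on one connected component of $\Bun_{G,K}$. Then the supremum defining $r(\F)$ is attained.
\label{cusp}
\end{proposition}

\begin{proof}
We work in the given component. Reduction theory provides a quasi-compact open substack $\mathscr{U}$ with the following property. A bundle $\PP$ on $X_k$ outside $\mathscr{U}$ is induced from a bundle $\PP_M$ for the Levi $M$ of a maximal parabolic $P$, and
\[ H^1(X_k,\mathfrak{u}_{\PP_M}) = 0 = H^0(X_k,\mathfrak{u}^-_{\PP_M}). \]
Here $\mathfrak{u}$ and $\mathfrak{u}^-$ are the nilradicals of $P$ and of the opposite parabolic $P^-$. Indeed, outside a bounded set some simple root has very large degree in the reduction of Section \ref{higgs}. Then so do all positive roots involving it, and the vanishing of $H^1$ splits the $P$-bundle.

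Apply Proposition \ref{max} to an affine cover of $\mathscr{U}$. Let $r$ be the resulting maximum, or $0$ if the set is empty. We may assume that $r < 1$. We claim that $\Psi_{y,a}\F = 0$ for all $y$, over all extensions of $K$, whenever $r < |a| < 1$. By Lemma \ref{average} this gives $r = r(\F) > 0$, as required. The claim holds when $y_k \in \mathscr{U}$. For the remaining points we use induction on $\dim\Aut(\PP)$, where $\PP = y_k$.

\emph{A contractive chart.} Choose a smooth affine chart $U_0 \to \Bun_M$ through $\PP_M$ on which the two vanishings hold. Then $U := U_0 \times_{\Bun_M} \Bun_{P^-}$ is smooth over $\Bun_G$. It is an iterated torsor over $U_0$ under vector bundles, and a central cocharacter of $M$ contracts it to $U_0$. After shrinking $U_0$, we have $U = U_0 \times \A^N$ with positive weights $n_i$, where $N = h^1(\mathfrak{u}^-)$. The sheaf $\F$ is equivariant on $U_K$. By the contraction principle, its $*$-restriction to $U_{0,K}$ is a shift of a constant term, hence zero.

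Write $y_k = (y_0,0)$. We assert that for $w \neq 0$ the bundle at $(y_0,w)$ has an automorphism group of smaller dimension than $\PP$. It specializes to $\PP$, so it suffices to show that it is not isomorphic to $\PP$. The locus in $U_k$ of bundles isomorphic to $\PP$ is smooth, of dimension
\[ \dim U_k - \dim\Bun_{G,k} - \dim\Aut(\PP). \]
We have $\dim\Bun_{G,k} = \dim\Bun_{M,k} + N - h^0(\mathfrak{u})$ and $\dim\Aut(\PP) \geq \dim\Aut(\PP_M) + h^0(\mathfrak{u})$. So this dimension is at most that of the locus in $U_{0,k}$ of bundles isomorphic to $\PP_M$. The two loci therefore agree near $y_k$. In particular the first cannot contain the orbit of $(y_0,w)$.

\emph{The inductive step.} Let $\mathscr{A}$ be the extension by zero of the restriction of $\overline{\F}$ to the complement of $U_0$. Let $\Omega$ be any closed ball of radius $r' \in (r,1)$ whose center reduces to $y_k$. By Lemma \ref{average}, it suffices to show that $R\Gamma(\Omega,\mathscr{A}) = 0$ for all such $\Omega$.

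Consider the continuous function $\max_i |w_i|^{1/n_i}$ on $\Omega$. By (b) of Section \ref{analytic}, it suffices to show that $\mathscr{A}$ has zero cohomology on each of its fibers. On the fiber over $0$ the sheaf vanishes. The fiber over $|\tau| > 0$ is carried by the action of $\tau^{-1}$ to a compact domain on which $\max_i |w_i| = 1$. This domain is stable under translations of size $r'$, because $\tau^{-1}$ is expanding. Its points reduce to $(y_0,w)$ with $w \neq 0$. So the inductive hypothesis and Lemma \ref{average} give the vanishing.
\end{proof}

\subsection{} A cocharacter $\gamma$ of $G$ acts on $\Bun_G^D$ through the inner automorphisms $\Ad_{\gamma(\tau)}$. This is the same as changing the level structure, so sheaves pulled back from $\Bun_G$ are equivariant. By Sumihiro's theorem \cite{S}, the quasi-projective charts of Section \ref{higgs} are covered by stable affine open subschemes.

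\begin{proposition}
Let $\F$ be perverse, and let $(y,a,\xi)$ be a type of radius $r(\F)$. Then $\xi$ is not rationally nilpotent.
\label{descent}
\end{proposition}

\begin{proof}
Suppose that $\xi$ vanishes on $\mathfrak{b}$ for some $B$-reduction of $y_k$. Choose the level structure on $y_k$ compatibly with this reduction, and let $\gamma$ be dominant regular. As $\tau \to 0$, the point $\tau y_k$ tends to the associated $T$-bundle.

Choose a stable affine neighborhood $U$ of the limit, with \'{e}tale coordinates $z_i$ which are homogeneous of weights $n_i$. Then $y \in U(\OO)$. The functions $v_i = (z_i - z_i(y))/a$ give a decomposition $T_{y_k}U_k = E^+ \times E^-$, according as $n_i \geq 0$ or $n_i < 0$. The factor $E^+$ is the tangent space to the attracting locus, which is open in $\Bun_B^D$. So $\xi$ vanishes on $E^+$.

Let $\varepsilon < 1$ be a real number close to $1$, and choose $\tau \in K$ with $|\tau| = \varepsilon^2$. The homogeneous generators of $\mathcal{O}(U)$ of negative weight vanish at $y_k$. So they are bounded away from $1$ on a fixed ball around $y$ of radius slightly larger than $|a|$. For $\varepsilon$ close to $1$, it follows that $\tau$ carries this ball into the integral points of $U$.

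The nearby cycles of $\F$ vanish on all balls of radius $|a|/\varepsilon$ in $U$, by the maximality of $|a|$ and Proposition \ref{max}(i). Apply $\tau^{-1}$ to these balls. We find that $\overline{\F}$ has zero cohomology on all translates, near the ball of radius $|a|$, of the polydisc
\[ \mathbb{D}_{\varepsilon} := \{ |v_i| \leq \varepsilon^{-1-2n_i} \}. \]
Its radii are greater than $1$ for $n_i \geq 0$ and less than $1$ for $n_i < 0$.

Let $S \to E^-$ be affine and \'{e}tale, and let $S_{\eta}$ be the generic fiber of its formal \'{e}tale lift. Then $\mathbb{D}_{\varepsilon}$ acts on
\[ \Omega_{\varepsilon} := S_{\eta} \times \prod_{n_i \geq 0} \{ |v_i| \leq \varepsilon^{-1-2n_i} \}. \]
By Lemma \ref{average}, we have $R\Gamma(\Omega_{\varepsilon},\overline{\F}) = 0$. Letting $\varepsilon \to 1$ and using (a) and (b) of Section \ref{analytic}, we get $R\Gamma(E^+ \times S,\Psi_{y,a}\overline{\F}) = 0$.

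Thus the $*$-pushforward of $\Psi_{y,a}\overline{\F}$ to $E^-$ vanishes. By Nakayama's lemma, so does that of $\Psi_{y,a}\F$. The same argument applies to the Verdier dual of $\F$, so the $!$-pushforward vanishes as well. Since $\xi$ factors through $E^-$, this gives $\Phi_{\xi}(\F) = 0$, a contradiction.
\end{proof}

\subsection{} The passage to cuspidal sheaves is provided by the next lemma.

\begin{lemma}
Let $\F$ and $\sigma$ be as in Theorem \ref{depth}. There are a Levi subgroup $M$ and a cuspidal simple perverse sheaf $\F_M$ on $\Bun_{M,K}$ with nilpotent singular support, such that:
\begin{enumerate}[(i)]
\item the parameter $\sigma_M$ of $\F_M$ induces $\sigma$;
\item if $\Psi_{y,a}\F_M \neq 0$ for some $y$, then $\Psi_{y',a}\F \neq 0$ for some $y'$.
\end{enumerate}
\label{levi}
\end{lemma}

\begin{proof}
Suppose that $\CT_*\F \neq 0$ for a proper parabolic $P$ with Levi $M$. By induction, it suffices to show that any simple constituent of $\CT_*\F$ has nilpotent singular support and satisfies (i) and (ii).

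Let $\gamma$ be a cocharacter defining $P$, and let $U \subset \Bun_G^D$ be a stable affine open subscheme. The fixed locus $U^0$ is open in $\Bun_M^D$, and the attractor is its preimage in $\Bun_P^D$. The map $\Bun_P^D \to \Bun_P \times_{\Bun_M} \Bun_M^D$ is a torsor under a unipotent group. So on $U^0$ the constant term is a shift of the hyperbolic restriction of $\F$. In particular it is constructible.

Hyperbolic restriction of equivariant sheaves commutes with $*$-pullback and $*$-pushforward along any change of base, hence with nearby and vanishing cycles (Theorem B in \cite{R2}). For $y \in U^0(\OO)$, the group $\G_m$ acts on $U_{y,a}$ with fixed locus $U^0_{y,a}$. Together with t-exactness, this proves (ii).

Next, a function $f$ on $U^0_K$ extends to an invariant function on $U_K$, whose differential along $U^0_K$ is the same Higgs field. If this is not in the singular support of $\F$ at some point, then the vanishing cycles of $\F$ are zero near that point. Hence so are those of $\CT_*\F$. This shows that $\CT_*\F$ has nilpotent singular support.

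Finally, let $\F'$ be a nonzero summand of $\CT_*\F$ in the spectral decomposition, with parameter $\sigma_M$. By adjunction there is a nonzero map $\Eis_!\F' \to \F$. The compatibility of the Langlands functor with Eisenstein series (Section 1.4 in \cite{GR}) says in particular that $\Eis_!\F'$ lies in the summand of the parameter induced from $\sigma_M$. This proves (i).
\end{proof}

\section{Rational nilpotence at small primes}

\subsection{} When Lemma \ref{rational} does not apply, a minimal type might be nilpotent, and then Theorem \ref{types} detects no ramification. The following substitute is needed only for the last assertion of Theorem \ref{depth}(ii).

\begin{proposition}
Let $\F$ be a Hecke eigensheaf whose eigenvalue $\sigma$ extends to $X$. Then every type $(y,a,\xi)$ of $\F$ is rationally nilpotent.
\label{small}
\end{proposition}

Reordering two modifications changes a characteristic class by a term supported on the diagonal, as is familiar from intersection theory on moduli of shtukas. We will take an $n$-fold difference of this kind, which is conveniently encoded by a non-separated base.

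Fix $x_0 \in X(\OO)$ disjoint from $D$, and put $C = (X \setminus D)^n$. Let $C_j \subset C$ be the closed locus where $x_j \in \{ x_0,\dots,x_{j-1} \}$. The intersection of all the $C_j$ is the section $o = (x_0,\dots,x_0)$. Glue $2^n$ copies of $C$, indexed by $\kappa \in \{ \pm \}^n$, by identifying the copies $\kappa$ and $\kappa'$ away from those $C_j$ with $\kappa_j \neq \kappa'_j$. We get an \'{e}tale map $q : \widetilde{C} \to C$ with an action of $\{ \pm \}^n$.

The summand of $q_!\e$ on which each factor acts by its sign is $o_*\e$. It is generated by the alternating sum of the $2^n$ lifts of $o$. So for any sheaf $\mathscr{N}$ on a stack over $C$, a morphism $\theta : q^*\mathscr{N} \to q^*\mathscr{N}[2n]$ gives by adjunction
\[ \partial\theta : o_*o^*\mathscr{N} \longrightarrow q_!q^*\mathscr{N} \longrightarrow \mathscr{N}[2n]. \]
This construction commutes with pullback, tensor product, and $!$-pushforward over $C$.

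To $\kappa$ we attach a word: start with the letter $0$, and add $j = 1,\dots,n$ in turn, on the left if $\kappa_j = +$ and on the right otherwise. Fix a dominant regular coweight $\lambda$. Over the copy $\kappa$, consider chains of modifications bounded by $\lambda$ at $x_1,\dots,x_n$, in the order of this word, with the output bundle on the left. Let $\QQ$ be the bundle standing at the position of the letter $0$.

On an overlap, the two words differ only in the order of letters whose points are distinct. So these convolution spaces glue to a space $\widetilde{Y}$ over $\widetilde{C}$. Their twisted products of intersection complexes glue as well, and so do the restrictions of $\QQ$ to the formal disc at $x_0$. The direct image of the glued sheaf on the Hecke stack is $q^*\Sat$, where $\Sat$ is now the Satake sheaf of $V = (V^{\lambda})^{\boxtimes n}$.

Let $R$ be the set of roots, let $m \geq 1$, and take $n = m|R|$. The invariant polynomial $\chi = \prod_{\alpha \in R}\alpha^m$ defines a characteristic class $\chi(\QQ_{x_0}) \in H^{2n}(\widetilde{Y})$. Multiplication by it gives $\theta : q^*\Sat \to q^*\Sat[2n]$. Since $\Sat$ is ULA over $C$, the map $\partial\theta$ is the Gysin map composed with an endomorphism $\Omega$ of $o^*\Sat$. The construction is local on the curve, so $\Omega \in \End_{\check{G}}((V^{\lambda})^{\otimes n})$.

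\begin{lemma}
The endomorphism $\Omega$ is nonzero.
\label{omega}
\end{lemma}

\begin{proof}
Restrict to the family in which the trivial bundle is modified by $\lambda(x_1 + \cdots + x_n)$. Along it $\Sat$ has rank one and the convolution maps are bijective.

Let $b_j$ be the class of the divisor in $\widetilde{C}$ given by $x_j = x_0$ in the copies with $\kappa_j = +$. On this family $\chi(\QQ_{x_0}) = \chi(\lambda)(b_1 + \cdots + b_n)^n$. A monomial which does not contain $b_j$ is invariant under the $j^{\text{th}}$ involution, so it is killed by $\partial$. The monomial $b_1 \cdots b_n$ is the class of one lift of $o$, so $\partial$ sends it to the Gysin map. Hence $\Omega$ acts on the highest weight line by $n!\,\chi(\lambda) \neq 0$.
\end{proof}

\subsection{} We now show that the same class vanishes on the locus which contributes to $\Phi_{\xi}$.

\begin{proof}[Proof of Proposition \ref{small}]
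By Theorem \ref{types}, $\xi$ is nilpotent. Suppose that it is not rationally nilpotent. Then $R$ is not empty.

Let $\QQ$ be any modification of $y_k$ for which $\xi$ has no poles. Reduction theory gives a $B$-reduction of $\QQ$ for which $\mathfrak{b}$ is filtered by line bundles whose degrees have a lower bound independent of $\QQ$. The map $\xi : \mathfrak{b} \to \omega$ is nonzero. So there is an $m$, independent of $\QQ$, such that $\xi$ does not vanish to order $m$ at $x_0$ with respect to $\QQ$. We use this $m$ in the construction above.

Pull back $\widetilde{Y}$ to $E = U_{y,a}$ along the output bundle. The special fiber is $E_k \times \widetilde{Y}_0$, where $\widetilde{Y}_0$ is the fiber over $y_k$. Take nearby cycles of the sheaf which computes $H_V\F$, tensor with $\LL_{-\xi}$, and apply $!$-pushforward along $E_k$. We get a sheaf $\mathscr{M}$ on $\widetilde{Y}_0$.

On each chart, automorphisms of $\QQ$ along the moving points act on the part of the chain to the left of $\QQ$. They give flows, as in the proof of Proposition \ref{support}. By Lemma \ref{flow}, $\mathscr{M}$ is supported on a reduced closed subscheme $Z$ on which $\xi$ has no poles with respect to $\QQ$.

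Let $Z' \to Z$ classify $T$-reductions of $\QQ|_{mx_0}$. It is an affine space bundle over a flag bundle, so pullback to it is injective on cohomology. The root components of $\xi|_{mx_0}$ form a section of a vector bundle on $Z'$ whose Euler class is $\chi(\QQ_{x_0})$. This section vanishes nowhere. Otherwise the leading coefficient of $\xi$ at $x_0$ would be a nonzero nilpotent element of $\mathfrak{t}^*$. Thus $\chi(\QQ_{x_0})$ vanishes on $Z$, and it acts by zero on $\mathscr{M}$.

The direct image of $\mathscr{M}$ on $\widetilde{C}_k$ is $q^*\mathscr{N}$, where
\[ \mathscr{N} = \Phi_{\xi}(\F) \otimes (V^{\lambda}_{\sigma})^{\boxtimes n}|_{C_k}. \]
We have shown that $\theta$ acts by zero on $q^*\mathscr{N}$.

On the other hand, on $H_V\F$ the map $\partial\theta$ is the Gysin map composed with $\Omega$. The same identity holds on $j_*H_V\F = j_*\F \boxtimes (V^{\lambda}_{\sigma})^{\boxtimes n}$, since a morphism into this sheaf is determined on the generic fiber. So it holds on $\mathscr{N}$. As $\mathscr{N}$ is lisse, its Gysin map $o^*\mathscr{N} \to o^!\mathscr{N}[2n]$ is an isomorphism. Hence $\Omega$ acts by zero on $\Phi_{\xi}(\F) \otimes (V^{\lambda})^{\otimes n}$, contrary to Lemma \ref{omega}.
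\end{proof}

\section{Proofs of Theorems \ref{depth} and \ref{stable}}

\subsection{} It remains to assemble the pieces.

\begin{proof}[Proof of Theorem \ref{depth} and Corollary \ref{hitchin}]
By Proposition \ref{max} and the invertibility of the Fourier transform, $\F$ has types of every radius less than $r(\F)$. By Theorem \ref{types}, $\sigma$ has good reduction on all discs of such a radius, so it is trivial on all smaller discs. Thus $r(\F) \leq r(\sigma)$, which is the inequality in (ii).

Choose $\F_M$ and $\sigma_M$ as in Lemma \ref{levi}. By Proposition \ref{cusp}, there are $y$ and $a$ with $|a| = r(\F_M)$ and $\Psi_{y,a}\F_M \neq 0$. Then $\F$ also has nonzero nearby cycles at the radius $|a|$, and
\[ |a| \leq r(\F) \leq r(\sigma) = r(\sigma_M). \]
If $|a| = 1$, both depths vanish. Otherwise $\F_M$ has a type $(y,a,\xi)$, and $\xi$ is not rationally nilpotent by Proposition \ref{descent}. Lemma \ref{eigen} and Proposition \ref{small} then show that $r(\sigma_M) < 1$. This proves (ii).

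Under the hypothesis of (i), Lemma \ref{rational} shows that $\xi$ is not nilpotent. So it has a nonzero eigenvalue $s$ at some $x$. By Theorem \ref{types}, the reduction of $\sigma_M$ on $X_{x,a}$ is nontrivial. Hence $r(\sigma) \leq |a|$, and all the inequalities above are equalities. This proves (i).

Moreover, $\F$ has types of radius $|a|$. By Theorem \ref{types}, they have the same Hitchin image, and their eigenvalues at $x$ are $W$-conjugate to $s \neq 0$. This proves the corollary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Let $|b| < r(\sigma)$. By Theorem \ref{types}, any type $(y,b,\xi)$ is nilpotent, so $\xi = 0$. Thus the Fourier transform of $\Psi_{y,b}\F$ is supported at the origin. The same holds for a lattice, since its Fourier transform is torsion-free and perverse. So $\Psi_{y,b}\overline{\F}$ is constant.

By (a) of Section \ref{analytic}, the local system $\overline{\F}$ therefore has the same sections on the closed and on the open ball of radius $|b|$. By (b), a section on a closed ball, or a germ at $y$, extends to a larger ball. It follows that every germ at $y$ extends to the open ball of radius $r(\sigma)$. So $\overline{\F}$, and hence $\F$, is trivial there. In particular the stalk of $\Psi_{y,a}\F$ at the origin has rank $\rho$.

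The Hitchin map on the cotangent space at $y_k$ is homogeneous, and its zero fiber is a single point. So it is finite. By Theorem \ref{types}, the Fourier transform of $\Psi_{y,a}\F$ is supported on one of its fibers. Being perverse up to shift, it is a sum of skyscraper sheaves in a single degree. This gives the decomposition, and the stalk at the origin gives $\sum m_{\xi} = \rho$.
\end{proof}

\end{document}
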